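\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{choice}{Choice of $\Gamma$}

\newcommand{\F}{\mathbf{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\epsilon}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Probabilistic generation with small diameter]{Probabilistic $\frac32$-Generation with Small Diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

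\begin{abstract}
Let $S$ be a large simple group of Lie type over a fixed finite field, and let $x$ be any nontrivial element of $S$. We prove that for almost all $y\in S$, every generating set containing $x$ and $y$ has diameter at most $(\log|S|)^C$, with $C$ absolute. Together with a theorem of Fulman--Garzoni--Guralnick, this shows that $x$ and a random element generate $S$ with polylogarithmic diameter, with probability bounded away from $0$. It also shows that, over a fixed field, Babai's conjecture holds once a single random element is added to an arbitrary generating set. The key step is a growth theorem, obtained by comparing $y$ with conjugates of $y$ that have a power in common with it.
\end{abstract}

\maketitle

\section{Introduction}

Two random elements of a large finite simple group almost surely generate it \cite{Di,KL,LS1}, and Guralnick and Kantor \cite{GK} showed that every nontrivial element lies in some generating pair. Kantor and Lubotzky \cite{KL} asked whether one generator can be prescribed and the other chosen at random. For groups of Lie type this was settled by Fulman, Garzoni and Guralnick \cite{FGG}: any nontrivial element and a random element generate with probability bounded away from zero. The hard case of their theorem is that of classical groups of large dimension over small fields.

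Such results are proved by excluding maximal subgroups, and they give no control on the length of the words needed to reach the whole group. Write $\diam(S,X)$ for the diameter of the undirected Cayley graph of $S$ with respect to a generating set $X$. Babai's conjecture \cite{BS} asserts that $\diam(S,X)\le(\log|S|)^C$ for all nonabelian finite simple groups. It is known in bounded rank \cite{BGT,PS}. For classical groups of large dimension $n$ over a small field $\F_q$, the general bound is $q^{O(n\log^2n)}$ \cite{HMPQ}. The conjecture is known when $X$ contains a transvection \cite{Ha,GHS,Eb} or, in $\SL_n(q)$, an element of bounded support \cite{JM}.

Random generators have also been studied. Two suffice in alternating groups \cite{BH,HSZ}. For classical groups over a fixed field, Eberhard and Jezernik \cite{EJ} proved Babai's bound for $q^{O(1)}$ random generators. Their work combined with \cite{Eb} gives it for three random generators in the non-orthogonal groups.

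We prove that one random element is enough, whatever nontrivial element accompanies it.

\begin{theorem}\label{t:main}
There is an absolute constant $C$ with the following property. Fix a prime power $q$ and $\eps>0$. Let $S$ be a simple group of Lie type over $\F_q$ whose order is large in terms of $q$ and $\eps$, and let $1\ne x\in S$. Then, for a proportion at least $1-\eps$ of the elements $y\in S$,
\[
\diam(S,X)\le(\log|S|)^C
\]
for every generating set $X$ of $S$ containing $x$ and $y$.
\end{theorem}

Combining this with \cite[Theorem 1.1]{FGG}, we obtain an efficient form of probabilistic $\frac32$-generation.

\begin{corollary}\label{c:32}
There are absolute constants $\eps_0>0$ and $C$ such that the following holds. Let $S$ be a simple group of Lie type over $\F_q$ whose order is large in terms of $q$, and let $1\neq x\in S$. With probability at least $\eps_0$, a random $y\in S$ satisfies $\gen{x,y}=S$ and $\diam(S,\{x,y\})\le(\log|S|)^C$.
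\end{corollary}

Taking $x$ to be a member of a given generating set, we obtain the following.

\begin{corollary}\label{c:add}
Fix $q$. Let $X$ be any generating set of a simple group $S$ of Lie type over $\F_q$, and let $y\in S$ be random. Then $\diam(S,X\cup\{y\})\le(\log|S|)^C$ with probability tending to $1$ as $|S|\to\infty$, uniformly in $X$.
\end{corollary}

The exponent $C$ does not depend on $q$, but the required size of $S$ does, and our proof does not make it explicit. We do not treat the range in which the rank and the field size grow independently.

The main ingredient is a growth theorem. Let $B_R(X)$ be the set of products of at most $R$ elements of $X\cup X^{-1}$. Let $\nu(g)$ be the \emph{support} of a matrix $g$, that is, the codimension of its largest eigenspace over the algebraic closure.

\begin{theorem}\label{t:growth}
Given $q$ and $\delta,\eps>0$, there is $K$ such that the following holds. Let $G$ be one of $\SL_n(q)$, $\SU_n(q)$, $\Sp_n(q)$, $\Omega^\varepsilon_n(q)$ with $n\ge K$. Let $x\in G$ be nonscalar, and assume that each of $x,x^2,\dots,x^K$ is scalar or has support greater than $K$. Then, with probability at least $1-\eps$, a random $y\in G$ satisfies
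\[
|B_{Kn^2}(x,y)|\ge|G|^{1-\delta}.
\]
\end{theorem}

The radius has the optimal order of magnitude, since $|B_R(x,y)|\le 5^R$.

\subsection{Idea of the proof}

The natural way to study a word in a random matrix is to expose the matrix along the trajectory of a few vectors, as in \cite{EJ}; for permutations the method goes back to \cite{BrS}. It stops working after about $n$ steps, when the whole matrix has been exposed. On the other hand, filling $G$ takes words of length at least a multiple of $n^2$. We use the method only to prove the following.
\begin{itemize}
\item[(i)] For fixed $k$, words of length $O(n)$ in $x$ and $y^k$ move a suitable bounded tuple of vectors to a large part of its orbit.
\end{itemize}

A typical $y$ has many invariant subspaces $W_1,\dots,W_M$ of bounded dimension, and a bounded power $y^k$ is trivial on all of them. Conjugating $y$ on $W_j$ alone gives an element $y_j=t_jy$, where $t_j$ has bounded support. (The construction resembles the bending of representations of an amalgam \cite{JoM}.) It has two useful properties.
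\begin{itemize}
\item[(ii)] The pairs $(x,y_j)$ and $(x,y)$ have the same distribution, and $y_j^k=y^k$.
\end{itemize}

Now evaluate one word at $(x,y_j)$ and at $(x,y)$. The ratio of the two values is a product of conjugates of $t_j$. By (i) and (ii), we can choose these conjugates almost freely, for all $j$ at once. So the ratios fill most of $G^M$, and most of the pairs $(x,y_j)$ must have a very large ball. By (ii), the same is then true of $(x,y)$ with high probability. Note that we never express $t_j$ as a word in the generators.

To deduce Theorem \ref{t:main}, we find a small classical subgroup inside a ball of polynomial radius. When Theorem \ref{t:growth} applies, this comes from the Bogolyubov theorem of Evra, Kindler and Lifshitz \cite{EKL}. Otherwise a power of $x$ has bounded support, and we construct the subgroup directly.

\subsection{Notation}

Throughout, $q$ is a fixed power of a prime $p$, and $G$ is as in Theorem \ref{t:growth} with $n\to\infty$. (In the orthogonal case, $q$ is odd if $n$ is odd.) The natural module is $V=\F^n$, where $\F=\F_q$ or $\F_{q^2}$. We write $I(V)$ for the full isometry group, which is $\GL(V)$ in the linear case. Groups act on the left, and random elements are uniform. The constants in $O(\cdot)$ and $\ll$ may depend on $q$ and on parameters declared to be fixed.

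Put $\V=V$, except in the linear case, where $\V=V\oplus V^*$. In that case spans, dimensions and linear independence are taken separately in $V$ and $V^*$, and the inner product of $v+\phi$ and $v'+\phi'$ is the pair $(\phi(v'),\phi'(v))$. A nondegenerate subspace then amounts to a decomposition $V=E\oplus E'$.

A \emph{$d$-frame} is an element of $\V^d$. It is \emph{free} if its entries are linearly independent. We use the following consequences of Witt's lemma, for bounded $d$ and a subspace $Y$ of bounded dimension. The group $G$ has $O(1)$ orbits on $\V^d$. If a frame is free modulo $Y$, then its orbit under the pointwise stabilizer of $Y$ has size $\gg|\V|^d$. This orbit consists of the frames that are free modulo $Y$ and have the same inner products with $Y$ and among themselves (and the same values of the quadratic form).

\section{Random elements}

\subsection{Characteristic polynomials}

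\begin{lemma}\label{l:typical}
Let $y\in G$ be random, and fix $\eps>0$.
\begin{itemize}
\item[(i)] For fixed $M$ there is $D$ such that, for large $n$, with probability at least $1-\eps$ there are $M$ pairwise orthogonal nondegenerate $y$-invariant subspaces of dimension between $12$ and $D$, on none of which $y$ is a scalar.
\item[(ii)] For fixed $k$, with probability at least $1-\eps$ we have $\nu(y^k)=n-O(1)$, and $y^k$ has at most $p^{O(n/\log n)}$ $k$-th roots in $G$.
\end{itemize}
\end{lemma}

\begin{proof}
As $|I(V):G|\ll1$, we may take $y$ random in $I(V)$. By a \emph{prime} we mean the set of roots of $ff^*$, where $f$ is irreducible over $\F$ with $f(0)\ne0$ and $f^*$ is the dual polynomial. In the linear case we take the roots of $f$ alone, and in the symplectic and orthogonal cases we exclude $\{1\}$ and $\{-1\}$. A prime has $a$ elements in the linear and unitary cases, and $2a$ elements otherwise. We call $Q=q^a$ its \emph{norm}. The number of primes of norm $q^a$ is asymptotic to $q^a/a$.

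Let $h$ be an isometry of a nondegenerate subspace $W$. By Witt's lemma, the expected number of $y$-invariant subspaces on which $y$ is isometrically conjugate to $h$ is $1/|C_{I(W)}(h)|$. Primary components of multiplicity $\mu$ at a given prime correspond to unipotent classes of $\GL_\mu(Q)$ or $\GU_\mu(Q)$, with the same centralizers \cite{Wa}. These groups have $Q^{\mu(\mu-1)}$ unipotent elements. Hence, for one prime or two distinct primes of norms $Q_i$,
\begin{equation}\label{e:primes}
\Pr(\text{the multiplicities are at least }\mu_i)\ll\prod_iQ_i^{-\mu_i}.
\end{equation}
In particular, the dimension of the component at a fixed prime is bounded in probability. The same is true of the components at $\pm1$; see \cite{Fu}.

(i) Consider the primes with $12\le a\le D/2$, and let $N$ be the number that occur with multiplicity one. For such a prime $f$, let $c_f=Q\pm1$ be the corresponding centralizer order. Applying \eqref{e:primes} on the orthogonal complement, we see that $f$ contributes to $N$ with probability $(1-O(1/Q))/c_f$. Two distinct primes both contribute with probability at most $1/(c_fc_{f'})$. With $\sigma=\sum1/c_f\asymp\log D$, it follows that $N$ has mean $\sigma-O(1)$ and variance $O(\sigma)$. Chebyshev's inequality gives (i).

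(ii) Call two distinct eigenvalues \emph{related} if they have the same $k$-th power. If a prime of norm $Q$ contains two related elements, then their $k$-th power is $\pm1$ or lies in a prime of norm at most $Q^{1/2}$. So there are $O(Q^{1/2})$ such primes. Moreover, a prime of large norm $Q$ is related to at most $k$ other primes, each of norm at least $Q^{1/k}$. By \eqref{e:primes}, the probability that some eigenvalue in a prime of norm greater than $Q_0$ is repeated, or is related to another eigenvalue, is
\[
\ll\sum_{Q=q^a>Q_0}\left(Q^{-1}+Q^{-1/2}+Q^{-1/k}\right).
\]
This is small when $Q_0$ is large.

Thus, with probability at least $1-\eps$, we have $V=V'\oplus V''$, where $\dim V'\ll1$ and every eigenvalue of $y^k$ on $V''$ is a simple eigenvalue on $V$. So $\nu(y^k)=n-O(1)$. The space $V''$ is a sum of $O(n/\log n)$ pairwise nonisomorphic irreducible $\gen{y^k}$-modules. A $k$-th root of $y^k$ commutes with $y^k$, so it acts on each of them as an element of a field. There are at most $k$ choices on each, and $O(1)$ choices on $V'$.
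\end{proof}

\subsection{Short words}

\begin{lemma}\label{l:short}
Fix $r$, $s$ and signs $\varepsilon_1,\dots,\varepsilon_r$. Let $h_1,\dots,h_{r-1}\in G$ satisfy $\nu(h_i)\to\infty$, let $f_0$ be a free $s$-frame, and let $g\in G$ be random. Put $f_i'=g^{\varepsilon_i}f_{i-1}$ and $f_i=h_if_i'$. Condition on $f_1',\dots,f_{r-1}'$. Then, outside an event of probability $o(1)$, every value of $f_r'$ has conditional probability $O(|\V|^{-s})$.
\end{lemma}

\begin{proof}
Suppose that $f_{i-1}$ is free modulo the span of the frames preceding it. Then $f_i'$ is conditionally uniform on a set of size $\gg|\V|^s$. Every nonzero linear combination of $1$ and $h_i$ has rank at least $\nu(h_i)$. So, for $Y$ of bounded dimension, the frames $f$ such that $(f,h_if)$ is not free modulo $Y$ have density $O(q^{-\nu(h_i)})$. With probability $1-o(1)$, therefore, $f_i$ is again free modulo the frames preceding it. The lemma follows by induction.
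\end{proof}

\subsection{Long words}\label{s:long}

In this subsection, dimensions and ranks are over $\F_p$. Let
\[
\Gamma=\SL(U_1)\times\dots\times\SL(U_r)\le G,
\]
where the $U_i$ are $\F_p$-spaces of dimension $\gg n$. Assume that, as a $\Gamma$-module,
\begin{equation}\label{e:module}
\V=\V_1\oplus\V_0,\qquad \V_1=\bigoplus_{i=1}^r(U_i\oplus U_i^*)^{e_i},
\end{equation}
where $r\ge1$ and the $e_i$ are fixed, and $\V_0$ is a trivial module of dimension $o(n)$. The letter $U$ will denote any one of the spaces $U_i,U_i^*$. An element of $\V$ has several \emph{coordinates} in each $U$. A \emph{projection} onto $U$ is a linear combination of the coordinate maps $\V\to U$.

A \emph{history} $Y$ is a family of subspaces $Y_U\le U$. The coordinates of a frame $f$ span a history $\gen f$. Define
\[
\Phi_Y(f)=\sum_U\dim U\cdot\dim\big((\gen f_U+Y_U)/Y_U\big).
\]
A $d$-frame is \emph{generic over $Y$} if $\Phi_Y(f)=d\dim\V_1$. This means that its coordinates in each $U$ are linearly independent modulo $Y_U$.

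\begin{proposition}\label{p:long}
Fix $d\ge1$ and $\eta>0$. There are constants $T,s,\gamma>0$ and an integer $L\ll n$ such that the following holds for large $n$. Let $\omega$ be a $d$-frame and let $z,a_0,\dots,a_T\in G$. Assume that
\begin{itemize}
\item[(H1)] $a_0\omega$ is generic over $\gen\omega$;
\item[(H2)] if $1\le i<j\le T$ and $\pi,\pi'$ are projections onto the same $U$, not both zero, then $(\pi a_i+\pi'a_j)z$ has rank at least $s$ on $\V_1$.
\end{itemize}
Let $c$ be a random element of the stabilizer $\Gamma_\omega$. Then, with probability at least $1-p^{-\gamma n}$, there are at least $p^{-\eta n}|\V|^d$ distinct frames of the form
\[
(a_{i_L}zc)\cdots(a_{i_1}zc)\,a_0\omega\qquad(1\le i_1,\dots,i_L\le T).
\]
\end{proposition}

\begin{proof}
Put $L=\lceil\beta n\rceil$, where $\beta>0$ is a small constant. All histories below have dimension $O(L)$. The constant in every term $O(L)$ depends only on $d$ and the $e_i$. So we may choose $\beta$ such that all these terms are less than $\eta n/4$ and less than $m/10$, where $m=\min\dim U_i$. Next choose a constant $T$ with $T^{L/2}\ge|\V|^d$. The constant $s$ is chosen last.

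We use two facts about frames $f$ of length at most $2d$.
\begin{itemize}
\item[(a)] Given the restriction of $c$ to a history $Y\supseteq\gen\omega$, the frame $cf$ is uniform on a set of size at least $p^{\Phi_Y(f)-O(L)}$. If $f$ is a $d$-frame generic over $Y$, this set has density $\gg1$ in a coset of the subspace of $\V_1^d$ whose coordinates annihilate $cY$.
\item[(b)] At most $p^{\Phi+O(L)+o(n)}$ frames $f$ satisfy $\Phi_Y(f)=\Phi$.
\end{itemize}
For (a), expose $c$ on one coordinate at a time. If $u\in U\smallsetminus Y_U$, then $cu$ is uniform among the vectors outside $cY_U$ that have the prescribed pairings with $cY_{U^*}$. For (b), first choose a maximal set of coordinates independent modulo $Y$, then the other coordinates, and then the components in $\V_0$.

Define a random \emph{run} as follows. Put $f_1=a_0\omega$, $Y_0=\gen\omega$ and $Y_j=Y_{j-1}+\gen{f_j}$. At step $j$, where $1\le j\le L$, expose $cf_j$. Call the step \emph{good} if the $2d$-frame $(a_izcf_j,\,a_{i'}zcf_j)$ is generic over $Y_j$ for all $1\le i<i'\le T$. Put $f_{j+1}=a_izcf_j$, where $i$ is uniform in $\{1,\dots,T\}$ if the step is good, and $i=1$ otherwise. Call the run \emph{good} if at least $L/2$ of its steps are good.

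\smallskip
\textbf{Step 1:} \emph{the run is good, except with exponentially small probability.}
If step $j$ is bad, then $\lambda(cf_j)\in(Y_j)_U$ for one of boundedly many maps
\[
\lambda\colon\V^d\to U,\qquad\lambda(w)=\sum_{l=1}^d(\pi_la_i+\pi_l'a_{i'})zw_l,
\]
where the projections $\pi_l,\pi_l'$ are not all zero. By (H2), the restriction $\lambda_1$ of $\lambda$ to $\V_1^d$ has rank at least $s$. Let $D_j\le\V_1^d$ be the subspace whose coordinates annihilate $cY_{j-1}$. Let $\rho_j(\lambda)$ be the rank of the map $D_j\to U/(Y_j)_U$ induced by $\lambda$. If $f_j$ is generic over $Y_{j-1}$, then by (a) the conditional probability that $\lambda(cf_j)\in(Y_j)_U$ is $O(p^{-\rho_j(\lambda)})$.

We always have $\rho_j(\lambda)\ge\operatorname{rank}\lambda_1-O(L)$. So $\rho_j(\lambda)\ge s$ unless $\lambda_1$ has rank $O(L)$. For each $\lambda$ of rank $O(L)$, let $I_\lambda$ be the history consisting of the image of $\lambda_1$. Let $J_\lambda$ be the history spanned by the components of the functionals $\xi\circ\lambda_1$ with $\xi\in U^*$, where we identify $(\V_1^d)^*$ with a sum of spaces $U_i^*$ and $U_i$. For the other maps $\lambda$ put $I_\lambda=J_\lambda=0$.

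Say that an \emph{accident} occurs at step $j$ if, for some $\lambda$, either $f_{j+1}$ is not generic over $Y_j+I_\lambda$, or $cf_j$ is not generic over $cY_{j-1}+J_\lambda$. Until the first accident, $f_j$ is generic over $Y_{j-1}$; for $j=1$ this is (H1). Both histories in the definition are known before $cf_j$ is exposed, and $f_{j+1}$ is the image of $cf_j$ under one of $T$ bijections. By (a) and (b), the first accident occurs at step $j$ with probability at most $p^{-m+O(L)+o(n)}\le p^{-m/2}$.

Suppose that there is no accident before step $j$. Then $Y_j\cap I_\lambda$ has dimension at most $\dim Y_1\ll1$, and $cY_{j-1}\cap J_\lambda$ has dimension at most $\dim Y_0\ll1$. A functional $\xi\circ\lambda_1$ vanishing on $D_j$ has all its components in $cY_{j-1}\cap J_\lambda$. Hence $\rho_j(\lambda)\ge s-O(1)$ for every $\lambda$. Choosing $s$ large, we get that step $j$ is bad with conditional probability at most $1/100$. The run is therefore good except with probability at most $Lp^{-m/2}+2^L100^{-L/2}$.

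\smallskip
\textbf{Step 2:} \emph{two good runs rarely have the same endpoint.}
Take two runs that are independent given $c$. The probability that they are good and make the same choices throughout is at most $T^{-L/2}\le|\V|^{-d}$.

Otherwise they first differ at a good step. From then on we expose the two runs together. Let $F_j$ be the $2d$-frame formed by their current frames. Let $\Phi_j$ be the value of $\Phi_Y(F_j)$, where $Y$ is the history spanned by $\omega$ and all earlier frames of both runs. Just after the runs separate, $\Phi_j=2d\dim\V_1$. If they have the same endpoint, then $\Phi_{L+1}\le d\dim\V_1$.

The frame $F_{j+1}$ is the image of $cF_j$ under one of $T^2$ bijections, and the history defining $\Phi_{j+1}$ is known before $cF_j$ is exposed. So (a) and (b) give
\begin{equation}\label{e:drop}
\Pr(\Phi_{j+1}=\Phi\mid\text{the past})\le p^{\Phi-\Phi_j+O(L)+o(n)}.
\end{equation}
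The number of possible values of $\Phi_j$ is bounded in terms of $d$ and the $e_i$. Hence so is the number of steps at which $\Phi_j$ attains a new minimum. If the endpoints agree, the drops at these steps add up to at least $d\dim\V_1$. Apply \eqref{e:drop} at these steps only, and sum over the $L^{O(1)}$ choices of steps and values. We get a probability at most $p^{-d\dim\V_1+O(L)+o(n)}$. Altogether, the probability that both runs are good and have the same endpoint is at most $p^{\eta n/3}|\V|^{-d}$.

\smallskip
Finally, let $\mu_c(f)$ be the probability, given $c$, that the run is good and ends at $f$. By the two steps and Markov's inequality, all but an exponentially small proportion of the elements $c$ satisfy
\[
\sum_f\mu_c(f)\ge\frac12\qquad\text{and}\qquad\sum_f\mu_c(f)^2\le p^{2\eta n/3}|\V|^{-d}.
\]
By the Cauchy--Schwarz inequality, the support of $\mu_c$ then has the required size.
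\end{proof}

\section{Group theory: preliminaries}

\subsection{Standard subgroups}

Let $E$ be a nondegenerate subspace of dimension $12$. A \emph{standard subgroup} on $E$ is the derived subgroup of $I(E)$, acting trivially on $E^\perp$. There is one exception: if $G$ is symplectic and $q$ is even, we take instead $\Omega(E)$, for a quadratic form on $E$ that polarizes to the symplectic form.

\begin{proposition}\label{p:finish}
Let $X$ generate $G$, and assume that $B_R(X)$ contains a standard subgroup. Then the diameter of $G/Z(G)$ with respect to the image of $X$ is $O(Rn^{C_0})$, where $C_0$ is absolute.
\end{proposition}

\begin{proof}
If $G$ is linear, unitary, or symplectic with $q$ odd, then a standard subgroup contains a transvection. By \cite{Eb}, a generating set of $\SL_n(q)$, $\SU_n(q)$ or $\Sp_n(q)$ containing a transvection has diameter at most $(n\log q)^{O(1)}$, with an absolute exponent. This gives the result.

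In the remaining cases $G=\Omega(W)$ for a quadratic space $(W,Q)$. Here $W=V$ in the orthogonal case. In the symplectic case $W$ has dimension $n+1$ and a nonsingular radical, with quotient $V$. In both cases the standard subgroup is $\Omega(E)$ for a nondegenerate $12$-space $E\le W$. For a nonzero singular vector $v$ and $u\in v^\perp$, consider the Eichler transformation
\[
\rho_{v,u}(w)=w+(w,v)u-(w,u)v-Q(u)(w,v)v.
\]
The map $u\mapsto\rho_{v,u}$ is a homomorphism. Its image $P_v\le G$ is transitive on the singular vectors $w$ with $(w,v)=1$, since $\rho_{v,w'-w}(w)=w'$. Also $g\rho_{v,u}g^{-1}=\rho_{gv,gu}$.

\smallskip
\textbf{Step 1.} \emph{Let $E,E'$ be nondegenerate $12$-spaces that are not perpendicular, and let $H=\gen{\Omega(E),\Omega(E')}$. Then $H$ contains $\rho_{v,u}$ for all singular $0\ne v\in E$ and all $u\in(E+E')\cap v^\perp$.}

Put $A_v=\{u\in v^\perp:\rho_{v,u}\in H\}$. This is an additive group containing $E\cap v^\perp$. Let $E''\le E'$ be a nondegenerate $6$-space not perpendicular to $E$; such subspaces span $E'$. The space $Z=E\cap E''^\perp$ is proper in $E$ and has dimension at least $6$, so it contains at least two singular points. We may therefore choose a singular $v\in Z$ and a vector $u\in E\cap v^\perp$ outside $Z$. The group $\Omega(E'')$ fixes $v$, so it preserves $A_v$. Thus $A_v$ contains a nonzero vector $hu-u\in E''$ with $h\in\Omega(E'')$, and by irreducibility over $\F_p$ it contains $E''$. Now $\Omega(E)$ is transitive on the nonzero singular vectors of $E$, and trivial on $W/E$. Hence $E''\subseteq A_v+E$ for every such $v$, and the claim follows.

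In particular, $H$ maps any nonzero singular vector of $E'$ to any nonzero singular vector of $E$. Note also that $|H|\ll1$, since $H$ is trivial on $(E+E')^\perp$ and on $W/(E+E')$.

\smallskip
\textbf{Step 2.} Let $\Sigma_r=\{gE:g\in B_r(X)\}$, and join two members if they are not perpendicular. The only $G$-invariant subspace containing $E$ is $W$, so $\Sigma_r$ spans $W$ for $r\ge n$. For such $r$, the connected components of $\Sigma_r$ give an orthogonal decomposition of $V$, and their number does not increase with $r$. It is thus the same for $r$ and $r+1$, for some $r\le2n$. Then $X$ permutes the summands. Since $G$ is primitive on $V$, the graph $\Sigma_r$ is connected.

We can therefore choose $E_0=E,E_1,\dots,E_l\in\Sigma_r$ spanning $W$, with $l\le n$, such that each $E_i$ with $i\ge1$ is not perpendicular to some earlier $E_j$. For such a pair, all elements of $\gen{\Omega(E_j),\Omega(E_i)}$ have length $O(R+n)$ in $X$.

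Fix a nonzero singular $v\in E$. By Step 1, for each $j$ there is $g_j\in\gen{\Omega(E_0),\dots,\Omega(E_j)}$ of length $O(n(R+n))$ mapping a singular vector $v_j\in E_j$ to $v$. For $i$ and $j$ as above, conjugation by $g_j$ gives the elements $\rho_{v,g_ju}$ with $u\in(E_j+E_i)\cap v_j^\perp$. The vectors $g_ju$ cover $E_i$ modulo $E_0+\dots+E_{i-1}$. By induction on $i$, they span $v^\perp$ over $\F_p$, together with $E\cap v^\perp$. So every element of $P_v$ has length $O(n^2(R+n))$.

If $v'$ and $v''$ are singular and not perpendicular to $v$, then $P_{v'}$ and $P_{v''}$ are conjugate under $P_v$. Taking $v''\in E$, we get the same length bound for all these $P_{v'}$. Every nonzero singular vector is non-perpendicular to some such $v'$. Repeating the argument, we get the bound for all Eichler transformations. These form a normal subset of $G$. By \cite{LS2}, a nontrivial normal subset $N$ of a simple group $S$ satisfies $N^m=S$ for some $m\ll\log|S|/\log|N|$. Here $m\ll n$, which completes the proof.
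\end{proof}

\subsection{Dense sets}

We use the following theorem \cite[Theorem 1.2]{EKL}. There is an absolute $C_1$ such that, if $A\subseteq\SL_h(q)$ has density $\alpha$, then $AA^{-1}AA^{-1}$ contains a subgroup of density at least $\alpha^{C_1}$ that is conjugate to a block subgroup $\SL_{h_0}(q)\times1$.

\begin{lemma}\label{l:dense}
There is an absolute constant $\delta>0$ such that, for large $n$, if $|B_R(X)|\ge|G|^{1-\delta}$ then $B_{O(Rn^2)}(X)$ contains a standard subgroup.
\end{lemma}

\begin{proof}
By the pigeonhole principle on cosets, $B_{2R}(X)$ has density at least $|G|^{-\delta}$ in every subgroup of $G$. In the linear case the lemma is immediate from \cite{EKL}.

Otherwise, let $E$ be a maximal totally singular subspace, and consider $\SL(E)\le G$ acting on $E$ and dually on a totally singular $F$ opposite to $E$. If $\delta$ is small, \cite{EKL} shows that $B_{8R}(X)$ contains $\SL(E_0)$ for some $E_0\le E$ of dimension at least $\frac12\dim E$. This group acts dually on some $F_0\le F$, and trivially on $(E_0+F_0)^\perp$.

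Let $N^+$ and $N^-$ be the unipotent radicals of the stabilizers of $E_0$ and $F_0$ in the classical group on $E_0\oplus F_0$. If $G$ is symplectic and $q$ is even, we use here the orthogonal group for which $E_0$ and $F_0$ are totally singular. Then $N^\pm$ consists of the alternating, symmetric (with $q$ odd) or skew-hermitian tensors, and it is an irreducible $\F_p\SL(E_0)$-module. For small $\delta$ we have $|N^\pm|\ge q^{n^2/40}>|G|^\delta$. So $B_{2R}(X)$ contains a nontrivial element of each $N^\pm$. Its $\SL(E_0)$-conjugates span $N^\pm$, whence $N^\pm\subseteq B_{O(Rn^2)}(X)$. Finally, the parts of $N^+$ and $N^-$ supported on six hyperbolic pairs generate a standard subgroup, which has bounded order.
\end{proof}

\subsection{Elements of bounded support}

As in \cite{JM}, we describe a configuration of conjugates by its Gram matrix. Here the powers of a random element supply any matrix we want.

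\begin{proposition}\label{p:bounded}
Fix $K$ and $\eps>0$. Let $x\in G$ be nonscalar with $\nu(x)\le K$. For large $n$, with probability at least $1-\eps$, a random $y\in G$ is such that $B_{O(1)}(x,y)$ contains a standard subgroup.
\end{proposition}

\begin{proof}
Write $x=\lambda x_0$, where $\lambda$ is a scalar isometry and $x_0$ is trivial on $E^\perp$ for a nondegenerate subspace $E$ of bounded dimension. Choose a nondegenerate $E_0\ge E$ of bounded even dimension at least $2\dim E+12$, and let $G_0$ be the derived subgroup of $I(E_0)$. Let $e$ be a basis frame of $E$, and let $e_1,\dots,e_N$ be its images under $G_0$. These span $E_0$. The corresponding conjugates of $x_0$ generate a group whose derived subgroup is $G_0$.

Let $A_i$ be the matrix of inner products between $e$ and $y^ie$. Expose $ye,y^2e,\dots$ in turn, for boundedly many steps. With probability $1-o(1)$, all the vectors obtained are linearly independent. Given the earlier frames, $y^ie$ is then uniform among the frames that are free modulo $ye,\dots,y^{i-1}e$ and have prescribed inner products with these and with themselves. The inner products with $e$ are further independent linear conditions. So any bounded number of the $A_i$ are asymptotically independent and uniform.

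The $N$-tuples of exponents $(2^{jN+1},\dots,2^{jN+N})$, for $1\le j\le J$, have all their positive differences distinct. Taking $J$ to be a large constant, we conclude that with probability at least $1-\eps$ there are bounded $b_1,\dots,b_N$ such that the frames $y^{b_i}e$ have the same inner products as the frames $e_i$.

Let $W$ be the span of the $y^{b_i}e$. Since $E_0$ is nondegenerate, the assignment $y^{b_i}e\mapsto e_i$ defines a form-preserving surjection $W\to E_0$, with kernel $Z=W\cap W^\perp$. Let $H$ be the derived subgroup of the group generated by the elements $y^{b_i}xy^{-b_i}$. The latter group has bounded order, so $H\subseteq B_{O(1)}(x,y)$. The group $H$ is trivial on $Z$ and on $\V/W$, and it induces $G_0$ on $W/Z\cong E_0$.

Put $H_0=G_0$, unless $G$ is symplectic and $q$ is even, in which case put $H_0=\Omega^+(E_0)$. Replace $H$ by the preimage of $H_0$. After choosing a complement to $Z$ in $W$, the group induced by $H$ on $W$ is a subgroup of $\Hom(E_0,Z)\rtimes H_0$ mapping onto $H_0$. Let $M$ be its intersection with $\Hom(E_0,Z)$. As an $\F_pH_0$-module, $\Hom(E_0,Z)/M$ is a direct sum of natural modules and their duals. In our dimensions these have trivial first cohomology \cite{JP}. So, for a suitable complement $\widetilde E$, the induced group is $M\rtimes H_0$.

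Thus some $H_1\le H$ preserves $\widetilde E$ and induces $H_0$ on it. The space $\widetilde E$ is nondegenerate, and all composition factors of $H_1$ on $\widetilde E^\perp$ are trivial. The last term of the derived series of $H_1$ therefore acts trivially on $\widetilde E^\perp$, and as $H_0$ on $\widetilde E$. It contains a standard subgroup.
\end{proof}

\subsection{Products of conjugates}

The next lemma converts large orbits on frames into large balls. We use the theorem of Larsen and Tiep \cite[Theorem A]{LT}: for an absolute $c>0$, every irreducible character $\chi$ of $G$ and every $t\in G$ satisfy
\[
|\chi(t)|\le\chi(1)^{1-c\log|t^G|/\log|G|}.
\]
We also use that the number $k(G)$ of conjugacy classes is $q^{O(n)}$ \cite{FG}.

\begin{lemma}\label{l:twist}
There is an absolute constant $\eta>0$ such that the following holds for fixed $M$ and large $n$. Let $t_1,\dots,t_M\in G$ be nonscalar, and put $t_0=1$. Let $\omega=(\omega_1,\dots,\omega_M)$ be a $d$-frame such that the stabilizer of the subframe $\omega_j$ centralizes $t_j$. Let $x,y\in G$ and $R\ge1$, and assume that
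\[
A\subseteq\bigcap_{j=0}^MB_R(x,t_jy)\qquad\text{and}\qquad|A\omega|\ge p^{-\eta n}|\V|^d.
\]
Then $\prod_{j=1}^M|B_{O(Rn)}(x,t_jy)|\ge|G|^{M-2}$.
\end{lemma}

\begin{proof}
Put $m=\lceil4n/c\rceil$. Since $|t_j^G|\ge q^{n/2}$ and $|G|\le q^{n^2}$, we have $|\chi(t_j)/\chi(1)|^m\le\chi(1)^{-2}$. By the Frobenius formula, a product of $m$ independent random conjugates of $t_j$ takes any given value with probability at most $k(G)/|G|$.

We may assume that $a\mapsto a\omega$ is injective on $A$. For $a_1,\dots,a_m\in A$, put
\[
g_j=(a_1t_jy)(a_2t_jy)\cdots(a_mt_jy)\in B_{m(R+1)}(x,t_jy),\qquad h_i=a_1ya_2y\cdots ya_i.
\]
Then
\begin{equation}\label{e:ratio}
g_jg_0^{-1}=(h_1t_jh_1^{-1})(h_2t_jh_2^{-1})\cdots(h_mt_jh_m^{-1}).
\end{equation}
The sequence $(h_1\omega,\dots,h_m\omega)$ determines $a_1,\dots,a_m$, so it takes $|A|^m$ values. The conjugate $h_it_jh_i^{-1}$ depends only on $h_i\omega_j$. By the first paragraph, a given value of \eqref{e:ratio} arises from at most $|G\omega_j|^mk(G)/|G|$ sequences $(h_i\omega_j)_i$. As $\prod_j|G\omega_j|\le|\V|^d$, the tuple $(g_jg_0^{-1})_{1\le j\le M}$ takes at least
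\[
p^{-\eta nm}\left(|G|/k(G)\right)^M\ge|G|^{M-1}
\]
values, provided that $\eta$ is small and $n$ is large. Since $g_0$ takes at most $|G|$ values, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

\subsection{Proof of Theorem \ref{t:growth}}

Suppose that the theorem fails for some $q,\delta,\eps$. Then there is a sequence of counterexamples $(G,x)$ with $K\to\infty$. Along it $n\to\infty$ and $\nu(x)\to\infty$. After passing to a subsequence, we are in one of two cases.
\begin{itemize}
\item[(A)] $\nu(x^i)\to\infty$ for every fixed $i\ge1$.
\item[(B)] $x$ has bounded order.
\end{itemize}
We show that, along a further subsequence, the conclusion holds with a radius $O(n^2)$. This will be a contradiction.

\begin{choice}
Let $N$ be a nondegenerate space of bounded dimension. An orthogonal sum of $r$ copies of $N$ can be written as $N\otimes_{\F_p}\F_p^r$, where $\F_p^r$ carries the dot product. The space $\F_p^r$ contains a hyperbolic subspace $U\oplus U^*$ with $\dim U=\lfloor r/2\rfloor-1$. Hence $\SL(U)$ acts by isometries on $N\otimes\F_p^r$, commuting with the diagonal action of $I(N)$.

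In case (A), write $\V$ as an orthogonal sum of hyperbolic planes and a space of bounded dimension. Let $\Gamma$ be the resulting group $\SL(U)$. Then \eqref{e:module} holds with $\dim\V_0\ll1$.

In case (B), write $\V$ as an orthogonal sum of orthogonally indecomposable $\gen x$-modules. Each of these is a sum of at most two indecomposable modules, so there are boundedly many isometry types. Pass to a subsequence along which the multiplicity of each type, divided by $n$, converges. Let $\Gamma$ be the product of the groups $\SL(U)$ attached to the types with positive limit. Then \eqref{e:module} holds, and $\Gamma$ centralizes $x$.
\end{choice}

In case (A) we may replace $x$ by a conjugate, and we do so to arrange that
\begin{equation}\label{e:rank}
\operatorname{rank}(\pi+\pi'x^i)\to\infty
\end{equation}
for every fixed $i\ge1$ and all projections $\pi,\pi'$ onto the same $U$, not both zero. To see that this is possible, assume $\pi'\neq0$, and take a free $s$-frame $f$ and a random $g\in G$. By Lemma \ref{l:short}, the $s$ vectors $\pi f+\pi'g^{-1}x^igf$ are linearly independent with probability $1-o(1)$. Now let $s$ and the range of $i$ grow slowly.

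Fix $M\ge4/(\delta\eps)$. Let $D$ be given by Lemma \ref{l:typical}(i) with $\eps/8$ in place of $\eps$, and let $k$ be the exponent of $\GL_D(q^2)$. Call $y$ \emph{typical} if it satisfies both conclusions of Lemma \ref{l:typical}. This depends only on the conjugacy class of $y$, and it fails with probability at most $\eps/4$.

Let $y_*$ represent a typical class, and let $W_1,\dots,W_M$ be the subspaces given by Lemma \ref{l:typical}(i). Let $\omega_*$ be the frame obtained by concatenating bases of the $W_j$, and let $d\le DM$ be its length. For random $g\in G$, put
\[
y=gy_*g^{-1},\qquad z=y^k,\qquad\omega=g\omega_*.
\]
Then $y$ is uniform in its class, and $z\omega=\omega$. Let $\eta$ be as in Lemma \ref{l:twist}, and let $T,s,\gamma,L$ be given by Proposition \ref{p:long}. There are only boundedly many values of $d$ to consider.

For any $z\in G$, define elements $a_0,\dots,a_T$ as follows.
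\begin{itemize}
\item[$\diamond$] In case (A), $a_0=x$ and $a_i=x^i$ for $i\ge1$.
\item[$\diamond$] In case (B), $a_0=b$ and $a_i=b^i$ for $i\ge1$, where $b=zxz^{-1}x$.
\end{itemize}
Call a pair $(z,\omega)$ with $z\omega=\omega$ \emph{admissible} if (H1) and (H2) hold. Call it \emph{successful} if $|B_R(x,z)\omega|\ge p^{-\eta n}|\V|^d$. Here $R\ll n$ is an upper bound for the length in $x$ and $z$ of the words $(a_{i_L}z)\cdots(a_{i_1}z)a_0$.

\smallskip
\textbf{Step 1:} \emph{our pair $(z,\omega)$ is admissible with probability $1-o(1)$.}
In case (A), condition (H2) follows from \eqref{e:rank}, because $\V_1$ has bounded codimension. The frame $\omega$ is uniform in an orbit of size $\gg|\V|^d$. So \eqref{e:rank} also shows that each of the boundedly many possible linear relations among the coordinates of $\omega$ and $x\omega$ has probability $o(1)$. This gives (H1).

In case (B), write $z=gz_*g^{-1}$, where $z_*=y_*^k$. Both $\nu(z_*)$ and $\nu(x)$ tend to infinity. We have
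\[
b\omega=gz_*g^{-1}xgz_*^{-1}g^{-1}xg\,\omega_*,
\]
and $\omega=g\omega_*$ is one of the intermediate frames. So Lemma \ref{l:short} gives (H1). For (H2), take a free $s$-frame $f$ with entries in $\V_1$. The element $b^jz$ is again a word of the kind considered in Lemma \ref{l:short}. For $i<j$, the frame $b^izf$ is one of the intermediate frames in the computation of $b^jzf$. Hence, if $\pi'\ne0$, the $s$ vectors $\pi b^izf+\pi'b^jzf$ are linearly independent with probability $1-o(1)$. If $\pi'=0$, we apply the lemma to $b^izf$ instead.

\smallskip
\textbf{Step 2:} \emph{with probability at least $1-\eps/2$, a random $y\in G$ is typical and its pair is successful.}
Let $\mathcal Z$ be the set of $z\in G$ that belong to some admissible but unsuccessful pair, with a frame of length at most $DM$.

Fix a frame $\omega$, and replace $z$ by $zc$ with $c\in\Gamma_\omega$. The elements $a_i$ do not change; in case (B) this is because $c$ commutes with $x$. Since $c$ preserves $\V_1$, admissibility does not change either. Apply Proposition \ref{p:long} to each coset of $\Gamma_\omega$ in $G_\omega$. We find that at most $p^{-\gamma n}|G_\omega|$ elements $z$ make $(z,\omega)$ admissible and unsuccessful. Now sum over $\omega$. As $G$ has $O(1)$ orbits on frames of bounded length, we obtain $|\mathcal Z|\ll p^{-\gamma n}|G|$.

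If $y$ is typical, then $y^k$ has at most $p^{o(n)}$ $k$-th roots. So the probability that $y$ is typical and $y^k\in\mathcal Z$ is $o(1)$. Together with Step 1, this proves the claim.

\smallskip
\textbf{Step 3:} \emph{changing $y$ on the subspaces $W_j$.}
Choose $u_j\in G$ that is trivial on $W_j^\perp$ and does not commute with $y_*$. This is possible because $y_*$ is not a scalar on $W_j$, and the derived subgroup of $I(W_j)$ is absolutely irreducible. Put
\[
y_j=gu_jy_*u_j^{-1}g^{-1}=t_jy.
\]
Each $y_j$ is uniform in the class of $y_*$. Since $y_*^k$ is trivial on $W_j$, it commutes with $u_j$, and so $y_j^k=z$. The element $t_j$ is nontrivial, and it is trivial on $(gW_j)^\perp$. Hence it is nonscalar, and it is centralized by the pointwise stabilizer of $gW_j$.

If $(z,\omega)$ is successful, then Lemma \ref{l:twist} applies to $A=B_R(x,z)$, with $kR$ in place of $R$. It gives a radius $R'\ll n^2$ such that
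\[
\prod_{j=1}^M|B_{R'}(x,y_j)|\ge|G|^{M-2}.
\]
Let $\mathcal Y$ be the set of $y'\in G$ with $|B_{R'}(x,y')|<|G|^{1-\delta}$. By the last inequality, at most $2/\delta$ of the $y_j$ lie in $\mathcal Y$. Taking expectations over $g$, we get, for every typical class,
\[
M\Pr(y\in\mathcal Y)=\sum_{j=1}^M\Pr(y_j\in\mathcal Y)\le\frac2\delta+M\Pr\big((z,\omega)\text{ is unsuccessful}\big).
\]
Averaging over the classes and using Step 2, we obtain $|\mathcal Y|/|G|\le2/(\delta M)+\eps/2\le\eps$. This proves Theorem \ref{t:growth}. \qed

\subsection{Conclusion}

For fixed $q$, all but finitely many simple groups of Lie type over $\F_q$ have the form $S=G/Z(G)$ with $n$ large. Lift $x$ to a nonscalar element of $G$. Let $\delta$ be as in Lemma \ref{l:dense}, and let $K$ be given by Theorem \ref{t:growth} for $q,\delta,\eps$.

If some power $x^i$ with $i\le K$ is nonscalar and has support at most $K$, we apply Proposition \ref{p:bounded} to $x^i$. Otherwise we apply Theorem \ref{t:growth} and Lemma \ref{l:dense}. In both cases, with probability at least $1-\eps$, the ball $B_{O(n^4)}(x,y)$ contains a standard subgroup.

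Let $y$ have this property, and let $X$ be a generating set of $S$ containing the images of $x$ and $y$. The preimage of $X$ generates $G$, so Proposition \ref{p:finish} gives $\diam(S,X)\ll n^{C_0+4}$. The implied constant depends only on $q$ and $\eps$. For large $n$ it follows that
\[
\diam(S,X)\le n^{C_0+5}\le(\log|S|)^{C_0+5}.
\]
This proves Theorem \ref{t:main}. \qed

\end{document}
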